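\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}

\newcommand{\CPb}{\overline{\mathbb{CP}}{}^{2}}
\newcommand{\CP}{{\mathbb{CP}}{}^{2}}
\newcommand{\hS}{\widehat{\Sigma}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}

\title[Genus two Lefschetz fibrations without sections]
{Lantern substitution and genus two\\ Lefschetz fibrations without sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Using lantern substitutions on a marked sphere, we factor the hyperelliptic involution into positive Dehn twists in a way that cannot be lifted to a factorization of a periodic mapping class with a marked point. By gluing copies of this word, we obtain genus two Lefschetz fibrations over $S^2$ that have no section, not even a continuous one. For each $k\geq 2$ there are infinitely many of them with total space homeomorphic but not diffeomorphic to $(2k-3)\CP\#(6k-3)\CPb$. We also construct hyperelliptic, fiber sum indecomposable Lefschetz fibrations without sections in every genus $g\geq 2$.
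\end{abstract}

\maketitle

\section{Introduction}

A Lefschetz fibration over $S^2$ is encoded by a factorization of the identity into positive Dehn twists, and it has a smooth section exactly when this factorization lifts to the mapping class group of the fiber with a marked point. Whether a section must exist is an old question \cite{Sm, On}, listed as Problem 2.22 in \cite{K3}. Hillman and Pedrotti \cite{HP} translated it into an equation in the fundamental group of the fiber. Baykur and Hamada \cite{BH} recently found the first fibrations without sections. Their examples have genus $7$ and $9$, and their obstruction is the class of a meridian in the fundamental group of the complement of a regular fiber. At the other end, a genus one fibration with singular fibers always has a section. To our knowledge, the question has remained open in genus two, and more generally for hyperelliptic fibrations.

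In this article we settle both cases. For every $k\geq 2$, we construct infinitely many genus two Lefschetz fibrations over $S^2$, with $6k$ nonseparating and $2k$ separating singular fibers, that have no continuous section (Theorem~\ref{main1}). The complement of a regular fiber is simply connected, so the obstruction of \cite{BH} vanishes. The total spaces are exotic copies of $(2k-3)\CP\#(6k-3)\CPb$. We then show that in every genus $g\geq2$ there is a hyperelliptic Lefschetz fibration that has no section and is not a fiber sum (Theorem~\ref{main2}). Stipsicz \cite{St} had conjectured that a fibration which is not a fiber sum has a section of square $-1$. Counterexamples are known \cite{Sa, BHa, BHM}, and ours show that the conjecture fails even when no condition is put on the section.

Our construction shares the use of lantern substitutions with that of Akhmedov and Park \cite{AP}. Following Endo and Gurtas \cite{EG}, they rearrange the monodromy of a branched cover until lantern substitutions can be made, and obtain a genus two fibration on an exotic $3\CP\#15\CPb$. For $k=3$ our fibrations have the same homeomorphism type and the same numbers of singular fibers as theirs. We make the substitutions downstairs, on a marked sphere, and lift the resulting words to two branched covers at once. The smaller cover is the fiber. The larger one shows that a section over a certain disk can never have periodic monodromy along the boundary. The second ingredient is a splitting theorem (Theorem~\ref{split}), proved with the curve graph, which forces a section to have periodic monodromy along such a circle when the gluing maps are complicated enough.

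Section 2 collects the relations that we use. In Section 3 we discuss sections and describe the two branched covers. Section 4 contains the facts we need about hyperbolic spaces and curve graphs, and Section 5 the splitting theorem. The main theorems are stated and proved in Section 6.

\section{Mapping Class Groups}

Let $\Sigma$ be a closed oriented surface of genus $g\geq2$, and put $\pi=\pi_1(\Sigma,*)$. We write $M_g$ and $M_{g,*}$ for the mapping class groups of $\Sigma$ and $(\Sigma,*)$, and $t_c$ for the right handed Dehn twist about $c$. The group $M_{g,*}$ acts faithfully on $\pi$. Our reference for standard facts is \cite{FM}.

\subsection{Hyperelliptic Mapping Classes}
Fix a hyperelliptic involution $\iota$. Let $Z=\{1,\iota\}$, and let $H_g$ be the centralizer of $\iota$ in $M_g$. Thus $H_2=M_2$. The presentation of Birman and Hilden \cite{BiH} gives the following.

\begin{lem}\label{ab}
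There is a homomorphism $H_g\to\mathbb{Z}/(4g+2)$ that vanishes on $\iota$, sends the twist about an $\iota$-invariant nonseparating curve to $1$, and sends the twist about an $\iota$-invariant separating curve of genus $h$ to $4h(2h+1)$.
\end{lem}

\subsection{Lantern Relation}
Let $S=\{p,q,u_1,\dots,u_{g+1}\}$ be the set of vertices, in this cyclic order, of a convex polygon inside a disk $\Delta\subset S^2$. Let $PB$ be the pure braid group of $(\Delta,S)$. For $I\subset S$, let $T_I\in PB$ be the twist about the boundary of a neighborhood of the convex hull of $I$. It is trivial if $I$ is a single point. We choose the direction of the cyclic order so that the lantern relation takes the form
\begin{equation}\label{lantern}
T_{I\cup J}\,T_{I\cup K}\,T_{J\cup K}=T_{I\cup J\cup K}\,T_I\,T_J\,T_K
\end{equation}
whenever $I,J,K$ lie in three disjoint arcs of the polygon that occur in this cyclic order. Repeated substitution gives the daisy relation of \cite{EMV}, in the following form.

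\begin{lem}\label{daisy}
List $S$ in cyclic order as $x,y_1,\dots,y_{g+2}$, and let $W_x$ be the word $T_{xy_1}\cdots T_{xy_{g+2}}$. Then $W_x=T_S\,T_{S\setminus x}^{-1}$.
\end{lem}

\begin{proof}
Put $J_i=\{y_1,\dots,y_i\}$. Relation \eqref{lantern} for $\{x\},J_i,\{y_{i+1}\}$ reads
\[
(T_{x\cup J_i}T_{J_i}^{-1})\,T_{xy_{i+1}}=T_{x\cup J_{i+1}}T_{J_{i+1}}^{-1}.
\]
Make this substitution for $i=1,\dots,g+1$ in turn.
\end{proof}

\section{Lefschetz Fibrations and Branched Covers}

\begin{defn}
A \emph{Lefschetz fibration} is a smooth map $f$ from a compact oriented $4$-manifold onto $S^2$ or a disk, with closed connected fibers, that has the form $z_1^2+z_2^2$ in oriented complex charts near each critical point. We assume that there are critical points, that they lie in distinct fibers, and that all vanishing cycles are essential. A \emph{section} is a continuous map $s$ with $f\circ s=\mathrm{id}$. The fibration is \emph{hyperelliptic} if its monodromy group is conjugate into $H_g$.
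\end{defn}

Let $P$ be the base with a small open disk removed around each critical value. We multiply loops so that the monodromy $\rho\colon\pi_1(P)\to M_g$ is a homomorphism. A section marks a point in each fiber, so it determines a lift $\tilde\rho\colon\pi_1(P)\to M_{g,*}$ of $\rho$, which we call its \emph{pointed monodromy}.

The pointed monodromy around a critical value $v$ is reducible, even if $s(v)$ is the critical point. Indeed, choose a Milnor ball around the critical point whose boundary misses $s(v)$. The boundary meets the fibers near $f^{-1}(v)$ in a trivial family of curves that are parallel to the vanishing cycle and miss the section.

Let $\hS\to\Sigma$ be a connected, finite, regular, unbranched cover. We call a simple closed curve $c\subset\Sigma$ \emph{liftable} if each component of its preimage maps homeomorphically to $c$. In that case $\hat t_c$ denotes the product of the twists about these components.

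\begin{lem}\label{obstruction}
Let $f\colon X\to D^2$ be a Lefschetz fibration with factorization $t_{c_1}\cdots t_{c_n}$. Suppose that all $c_i$ are liftable, and that $\hat t_{c_1}\cdots\hat t_{c_n}$ is isotopic to a map without fixed points. Then the pointed monodromy along $\partial D^2$ of any section has infinite order.
\end{lem}

\begin{proof}
Since $\pi_1(X)=\pi/\langle\!\langle c_1,\dots,c_n\rangle\!\rangle$, the cover extends to an unbranched cover $\widehat X\to X$. The map $\widehat X\to D^2$ has regular fiber $\hS$ and local monodromies $\hat t_{c_i}$. A section of $f$ lifts to $\widehat X$, because $D^2$ is simply connected. Let $\gamma$ and $\hat\gamma$ be the pointed monodromies along $\partial D^2$ of the section and of its lift. As an automorphism, $\hat\gamma$ is the restriction of $\gamma$ to $\pi_1(\hS)$.

If $\gamma$ has finite order, then so does $\hat\gamma$. By Nielsen's realization theorem, $\hat t_{c_1}\cdots\hat t_{c_n}$ is then isotopic to an orientation preserving periodic map with a fixed point. Such a map is either the identity or has only isolated fixed points of index $1$. In both cases its Lefschetz number is nonzero, which contradicts the hypothesis.
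\end{proof}

When $t_{c_1}\cdots t_{c_n}=1$, this lemma detects the meridian obstruction of \cite{BH} in a finite quotient. Our main use of it is for factorizations of $\iota$.

We now specify the covers. Let $A$ be the abelian group with generators $e_x$, $x\in S$, and relations $e_x^2=1$ and $\prod_xe_x=1$. Let $\hS\to S^2$ be the $A$-cover branched over $S$ with monodromy $e_x$ around $x$. The only nontrivial elements of $A$ with fixed points are the $e_x$. As $|S|\geq5$, it follows that
\begin{equation}\label{free}
e_pe_q \text{ acts on } \hS \text{ without fixed points.}
\end{equation}
Let $V=\{1,\sigma,\iota,\sigma\iota\}$ be the Klein four-group, and define $\theta\colon A\to V$ by
\[
\theta(e_p)=\sigma,\qquad\theta(e_q)=\sigma\iota^{g+1},\qquad\theta(e_{u_j})=\iota .
\]
The kernel of $\theta$ acts freely, and the quotient has Euler characteristic $8-2|S|=2-2g$. From now on we identify this quotient with $\Sigma$. The surface $\Sigma/\iota$ is the double cover of $S^2$ branched at $p$ and $q$, so $\iota$ is a hyperelliptic involution.

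A pure braid $\beta$ acts trivially on $H_1(S^2\setminus S)$. It therefore has unique lifts $\hat\beta$ to $\hS$ and $\bar\beta$ to $\Sigma$ that are the identity over $S^2\setminus\Delta$, and these commute with $A$ and $V$ respectively. Both lifts define homomorphisms on $PB$. We put
\[
\Gamma=\{\bar\beta:\beta\in PB\}\subset H_g ,
\]
and note that every element of $\Gamma$ commutes with $\sigma$.

\begin{lem}\label{lifts}
Let $T\in PB$ be the twist about any curve in $\Delta$ that encloses exactly the set $I\subset S$.
\begin{enumerate}
\item If $I=\{p,u_j\}$ or $\{q,u_j\}$, then $\overline T=t_c$ and $\widehat T=\hat t_c$ for a liftable nonseparating curve $c$.
\item If $g$ is even and $I=\{p,q\}$, the same holds with $c$ separating of genus $g/2$.
\item If $g$ is odd and $I=\{p,q,u_j\}$, then $\overline T{}^2=t_ct_{c'}$ and $\widehat T^2=\hat t_c\hat t_{c'}$ for two liftable separating curves of genus $(g-1)/2$.
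\end{enumerate}
All of these curves are $\iota$-invariant. Moreover, $\widehat T_S$ is isotopic to the identity and $\widehat W_x$ to $e_x$. Likewise $\overline T_S=1$ and $\overline W_x=\theta(e_x)$ in $M_g$.
\end{lem}

\begin{proof}
Put $e_I=\prod_{x\in I}e_x$. The map $\widehat T$ is the identity over the outer disk bounded by the curve, and equals $e_I$ over the inner disk. If $e_I\neq1$, it is a right handed half twist along each component of the preimage of the curve. The same holds for $\overline T$, with $\theta(e_I)$ in place of $e_I$.

In (1) and (2), write $I=\{x,y\}$. Then $\theta$ maps $\langle e_x,e_y\rangle$ isomorphically onto $V$. So the preimage of the inner disk in $\Sigma$ is one annulus, and each component of its preimage in $\hS$ maps homeomorphically onto that annulus. On each annulus the two half twists add up to one Dehn twist about the core. The preimage of the outer disk in $\Sigma$ is connected in case (1). In case (2) it consists of two double covers of a disk, each with $g+1$ branch points.

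In (3) we have $\theta(e_I)=\iota$. So the curve has two $\iota$-invariant preimages $c,c'$ in $\Sigma$, and all its preimages in $\Sigma$ and in $\hS$ cover it twice. Thus $c$ and $c'$ are liftable, and squaring turns the half twists into Dehn twists. Each of $c,c'$ bounds a double cover of the outer disk with $g$ branch points.

Finally, if $I=S$ or $I=S\setminus x$, the preimage of the outer disk is a union of disks. Hence $\widehat T_I$ is isotopic to $e_I$, which is $1$ or $e_x$, and similarly on $\Sigma$. Now use Lemma~\ref{daisy}.
\end{proof}

\begin{exmp}\label{W}
Let $g$ be even. By Lemma~\ref{lifts}, the word $W_p$ lifts to a factorization of $\sigma$ into $g+1$ nonseparating twists and one separating twist. Factorizations of $\sigma$ of this kind are due to Matsumoto \cite{Ma} for $g=2$, and to Cadavid and Korkmaz in general; see \cite{Ko}. Instead of squaring $W_p$, we multiply it by $W_q$, which lifts to $\sigma\iota$. The word
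\[
W=W_pW_q
\]
lifts to a positive factorization $\overline W$ of $\iota$, with $2g+2$ nonseparating and two separating twists. On $\hS$ it lifts to the free involution $e_pe_q$.
\end{exmp}

The last property survives when the letters are conjugated independently.

\begin{prop}\label{key}
Let $g$ be even. Let $\beta$ be a product, in any order, of $PB$-conjugates of the letters in a nonempty set of positions of the word $W$, each position being used once. If $\bar\beta\in Z$, then all positions are used and $\hat\beta$ is isotopic to $e_pe_q$. The first conclusion also holds for the word $W_p^2$.
\end{prop}

\begin{proof}
The homomorphism of Lemma~\ref{ab} sends a separating twist of genus $g/2$ to $2g(g+1)\equiv g \pmod{4g+2}$. So each of the two words has $2g+2$ letters of weight $1$ and two letters of weight $g$. The total weight is $4g+2$, and no nonempty proper subset has weight divisible by $4g+2$. This proves the first conclusion.

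Since $\bar\beta$ is isotopic to a deck transformation, the Birman--Hilden theorem for regular covers \cite{MH} shows that $\beta$ is trivial in the mapping class group of $(S^2,S)$. By the capping and Birman exact sequences, the kernel of the map from $PB$ to that group is generated by $T_S$ and the $T_{S\setminus x}$, and hence by $T_S$ and the $W_x$. Write $\beta$ in these generators, with exponent sums $a$ and $a_x$ respectively. By Lemma~\ref{lifts}, $\hat\beta$ is isotopic to $\prod e_x^{a_x}$.

The linking number of the strands $x$ and $y$ in $\beta$ is $a+a_x+a_y$. It equals their linking number in $W$, which is $\epsilon_x+\epsilon_y$, where $\epsilon_p=\epsilon_q=1$ and $\epsilon_{u_j}=0$. As this holds for all pairs, $a_x-\epsilon_x$ does not depend on $x$. Since $\prod e_x=1$, we get $\prod e_x^{a_x}=e_pe_q$.
\end{proof}

\section{Hyperbolic Spaces and Curve Graphs}

\subsection{Short Pants Decompositions}
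We write $(x\cdot y)_w=\frac12\big(d(w,x)+d(w,y)-d(x,y)\big)$. For a hyperbolic geodesic space \cite{BrH}, we choose $\delta$ so that
\begin{equation}\label{four}
(x\cdot z)_w\geq\min\{(x\cdot y)_w,(y\cdot z)_w\}-\delta ,
\end{equation}
and so that the points of $[w,x]$ and $[w,y]$ at any distance $t\leq(x\cdot y)_w$ from $w$ are within $\delta$ of each other. The \emph{translation length} of an isometry $h$ is $\tau(h)=\lim d(x,h^ix)/i$. It is at most $d(x,hx)$ for every $x$. We use two standard estimates.

\begin{lem}\label{hyp}
\begin{enumerate}
\item Suppose that $d(w,w')\leq s\leq t\leq\min\{(x\cdot y)_w,\,d(w',y)\}$. Then the point of $[w,x]$ at distance $t$ from $w$ and the point of $[w',y]$ at distance $t$ from $w'$ are within $s+2\delta$ of each other.
\item Suppose that $(z_{i-1}\cdot z_{i+1})_{z_i}\leq a$ and $d(z_i,z_{i+1})>2a+2\delta$ for all $i$. Then $d(z_0,z_r)\geq\sum_{i<r}\big(d(z_i,z_{i+1})-2a-2\delta\big)$.
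\end{enumerate}
\end{lem}

\begin{proof}
For (1), compare $[w,x]$ with $[w,y]$ starting from $w$, and then $[y,w]$ with $[y,w']$ starting from $y$. This costs $2\delta$ and shifts the parameter by at most $s$. For (2), it suffices to show that $(z_0\cdot z_{i+1})_{z_i}\leq a+\delta$. If this holds for $i-1$, then $(z_0\cdot z_{i-1})_{z_i}>a+\delta$, and \eqref{four} gives it for $i$.
\end{proof}

The next lemma is a coarse analogue of Bers' theorem on short pants decompositions. Its proof is a shortening argument in the spirit of the Nielsen methods of \cite{KW}. The action need not be faithful or proper.

\begin{lem}\label{pants}
Given $\delta$, $n\geq3$ and $\kappa\geq0$, there is a constant $C$ with the following property. Let $P$ be a sphere with $n$ holes. Let $\pi_1(P)$ act by isometries on a $\delta$-hyperbolic geodesic space, so that each boundary curve has $\tau\leq\kappa$. Then $P$ has a pants decomposition in which the group of each pair of pants has generators $a,b$ such that $a,b,ab$ represent its three boundary curves and move a common point by at most $C$.
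\end{lem}

\begin{proof}
A \emph{spine} is a graph $\Theta$ in the interior of $P$, with all valences at least three, whose complement is a collar of $\partial P$. It has fewer than $3n$ edges. Each boundary curve of $P$ determines a closed edge path in $\Theta$, its \emph{boundary cycle}, with fewer than $6n$ edges. A \emph{realization} of $\Theta$ is an equivariant map from its universal cover to the space that sends edges to geodesics. It assigns a length to each edge. Choose a spine and a realization whose total length is within $1$ of the infimum over all such pairs.

Put $\kappa_0=0$, and define
\[
s_j=6n\kappa_j,\qquad t_j=s_j+2\delta+2,\qquad\kappa_{j+1}=\kappa+2t_j+3s_j+2\delta .
\]
For some $j<3n$, no edge has length in $(\kappa_j,\kappa_{j+1}]$. Write $s=s_j$ and $t=t_j$. Call an edge \emph{long} if its length exceeds $\kappa_{j+1}$, and \emph{short} otherwise.

\smallskip
\noindent\emph{Claim. Either all edges are short, or $P$ contains an essential nonperipheral simple closed curve with $\tau\leq s$.}
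\smallskip

Assume that there is no such curve. Consider a subpath $e\,w\,e'$ of a boundary cycle, read periodically, where $e,e'$ are long oriented edges and $w$ is a possibly empty path of short edges. Then $w$ has length at most $s$. Lift this path, and let $[x,y]$ and $[y',x']$ be the images of $e$ and $e'$. We show that
\begin{equation}\label{nofold}
(x\cdot x')_y<t .
\end{equation}
Let $v$ be the point of $e$ at distance $t$ from its end, and $v'$ the point of $e'$ at distance $t$ from its beginning. If \eqref{nofold} fails, their images are within $s+2\delta=t-2$ by Lemma~\ref{hyp}(1). Add to $\Theta$ an edge from $v$ to $v'$, running in the collar parallel to the subpath, and realize it by a geodesic. It cuts a disk off the collar. There are two cases.

\begin{itemize}
\item Suppose that $e'$ is not the reverse of $e$. Then the segment of $e$ after $v$ occurs only once in the boundary of the disk. This is true also when $e'=e$, because $e$ is longer than $2t$. Delete this segment.

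\item Suppose that $e'$ is the reverse of $e$. Since $P$ is planar, $e$ separates $\Theta$, and both components contain cycles. The loop $w$ is homotopic to a boundary curve of a regular neighborhood of the component $\Theta'$ at the end of $e$. If $\Theta'$ had rank at least two, this curve would be essential and nonperipheral with $\tau\leq s$. So $\Theta'$ has rank one, and by the valence condition it is the single loop $w$. Delete this loop and the segment of $e$ after $v$.
\end{itemize}

In both cases the complement of the new graph is again a collar of $\partial P$, and the total length has dropped by at least $2$. Pruning free edges, and straightening edges through vertices of valence two, gives a spine without increasing the length. This contradicts our choice and proves \eqref{nofold}.

Suppose now that there is a long edge, and lift a boundary cycle that contains it to a line. Let $z_i$, $i\in\mathbb{Z}$, be the images of the terminal points of the successive long edges on this line. By \eqref{nofold} we have $(z_{i-1}\cdot z_{i+1})_{z_i}\leq t+s$. Also
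\[
d(z_i,z_{i+1})>\kappa_{j+1}-s=\kappa+2(t+s)+2\delta .
\]
These distances are periodic in $i$, so Lemma~\ref{hyp}(2) shows that the boundary curve has $\tau>\kappa$. This contradiction proves the Claim.

We finish by induction on $n$. If $n=3$, all edges are short. The spine is a theta graph, a dumbbell or a figure eight, and in each case $a$ and $b$ can be taken to be loops of at most three edges at a common vertex.

Let $n\geq4$. If all edges are short, delete an edge that lies on two different boundary cycles. The merged cycle represents a simple closed curve around two holes, and its length is at most $s$. So in either case of the Claim there is an essential nonperipheral simple closed curve with $\tau\leq s_{3n}$. Cut along it and apply the inductive hypothesis to both pieces, with $\max\{\kappa,s_{3n}\}$ in place of $\kappa$.
\end{proof}

\subsection{Curve Graphs}
Let $\cC$ and $\cC_*$ be the curve graphs of $\Sigma$ and $\Sigma\setminus\{*\}$. Forgetting the puncture gives a $1$-Lipschitz map $\Pi\colon\cC_*\to\cC$, which is equivariant with respect to $M_{g,*}\to M_g$; see \cite{KLS}.

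\begin{thm}[\cite{MM, Bo}]\label{cc}
The graphs $\cC$ and $\cC_*$ are hyperbolic, and the translation lengths of pseudo-Anosov classes are bounded below by some $\tau_0(g)>0$. The actions of $M_g$ and $M_{g,*}$ are acylindrical: for each $r$ there are $R,M\geq1$ such that, for any two points at distance at least $R$, at most $M$ elements move both by at most $r$.
\end{thm}

A pseudo-Anosov class $\phi\in M_g$ lies in a unique maximal virtually cyclic subgroup $E(\phi)$. This subgroup contains every element that commutes with a nontrivial power of $\phi$, and every element that fixes one of the two fixed points $\phi^\pm\in\partial\cC$ \cite[Section 6]{DGO}. We need the following result of Hull \cite[Lemmas 5.5 and 5.6]{Hu}, stated here for the action on $\cC$; see also \cite[Section 5]{AMS}.

\begin{thm}\label{special}
Let $H\subset M_g$ be a subgroup that contains a pseudo-Anosov class and is not virtually cyclic. Then there is a unique maximal finite subgroup $F\subset M_g$ normalized by $H$, and there is a pseudo-Anosov class $\phi\in H$ with $E(\phi)=\langle\phi\rangle\times F$.
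\end{thm}

\begin{lem}\label{axis}
For each $C$ there is $C'=C'(g,C)$ with the following property. If $\gamma\in M_{g,*}$ has infinite order and moves each of $x,x'\in\cC_*$ by at most $C$, then $d(x',\gamma^ix)\leq C'$ for some $i\in\mathbb{Z}$.
\end{lem}

\begin{proof}
If $\gamma$ is pseudo-Anosov, then $\tau_0|i|\leq d(x,\gamma^ix)\leq C|i|$, and likewise for $x'$. The two orbits are uniform quasi-geodesics at finite Hausdorff distance, so the Morse lemma applies.

Otherwise $\gamma$ is reducible, and there is a vertex $y$ with $d(y,\gamma^iy)\leq1$ for all $i$. Take $R,M$ from Theorem~\ref{cc} for $r=1+2\delta$. If $d(x,y)\geq R+MC$, then $(x\cdot\gamma^ix)_y\geq R$ for $0\leq i\leq M$. By Lemma~\ref{hyp}(1), these $M+1$ distinct powers move both $y$ and the point of $[y,x]$ at distance $R$ from $y$ by at most $r$, which is impossible. Hence $x$ lies within $R+MC$ of $y$, and so does $x'$.
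\end{proof}

\section{Splitting of Sections}

\begin{defn}
Subgroups $\Gamma_1,\dots,\Gamma_k$ of $H_g$ containing $Z$ are \emph{$L$-separated} if the group $G$ that they generate is their free product amalgamated over $Z$, and every element of $G$ that is not conjugate in $G$ into some $\Gamma_j$ has translation length greater than $L$ on $\cC$.
\end{defn}

Such a group $G$ acts on its Bass--Serre tree, whose vertices are the cosets of $Z$ and of the $\Gamma_j$. All edge stabilizers equal $Z$. Hence an element of $G\setminus Z$ fixes at most one vertex. In particular,
\begin{equation}\label{malnormal}
h\in\Gamma_i\setminus Z,\ \ a\in G,\ \ aha^{-1}\in\Gamma_j\quad\Longrightarrow\quad i=j\ \text{ and }\ a\in\Gamma_j .
\end{equation}

\begin{lem}\label{serre}
If finitely many elements of $G$ each move a point $y\in\cC$ by at most $L/2$, then they fix a common vertex of the tree.
\end{lem}

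\begin{proof}
The elements and their pairwise products have $\tau\leq L$, so each of them fixes a vertex. Serre's lemma \cite[I.6.5]{Se} then gives a common fixed vertex.
\end{proof}

\begin{thm}\label{split}
For $g\geq2$ and $n\geq3$ there is $L=L(g,n)$ with the following property. Let $f$ be a genus $g$ Lefschetz fibration over $S^2$ with $n$ critical points, whose monodromy lies in a group $G$ generated by $L$-separated subgroups. Then for every section of $f$ there is a possibly empty family of curves, forming part of a pants decomposition of $P$, such that
\begin{enumerate}
\item each curve has monodromy in $Z$ and pointed monodromy of finite order;
\item the monodromy group of each complementary component fixes a vertex of the Bass--Serre tree.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\pi_1(P)$ act on $\cC_*$ through $\tilde\rho$. The boundary curves act by reducible classes, so they have $\tau=0$. Take the pants decomposition and the constant $C$ given by Lemma~\ref{pants}, and take $C'$ from Lemma~\ref{axis}. Put $L=2(C+2nC')$. Call a curve of the decomposition \emph{central} if its monodromy lies in $Z$. Our family consists of the central curves whose pointed monodromy has finite order, so (1) holds.

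Let $P'$ be a complementary component. The dual graph of its pants decomposition is a tree. Proceeding outward along this tree, we choose for each pair of pants $Q\subset P'$ a lift to the universal cover, a triple $a,b,ab$ generating the stabilizer of this lift, and a point $x_Q\in\cC_*$, as in Lemma~\ref{pants}. By translating each new choice, we arrange that adjacent pants have adjacent lifts, and that the stabilizer of their common boundary line is generated by a member of each triple. The triples together generate $\pi_1(P')$. Put $y_Q=\Pi(x_Q)$.

Suppose that $Q,Q'\subset P'$ are adjacent along a central curve. Its pointed monodromy $\gamma$ has infinite order and moves $x_Q$ and $x_{Q'}$ by at most $C$. So $d(x_{Q'},\gamma^ix_Q)\leq C'$ for some $i$. Since $\gamma$ projects into $Z$, the point $y_{Q'}$ lies within $C'$ of $y_Q$ or of $\iota y_Q$. As $\iota$ is central in $G$, we obtain
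\[
|d(y_Q,hy_Q)-d(y_{Q'},hy_{Q'})|\leq2C'\qquad\text{for all }h\in G .
\]

Now cut $P'$ along its noncentral curves. Each resulting piece has fewer than $n$ pairs of pants, so the monodromies of all its triples move one point $y_Q$ by at most $C+2nC'=L/2$. By Lemma~\ref{serre} they fix a vertex of the tree. The monodromy groups of two adjacent pieces share an element of $G\setminus Z$, so the two vertices coincide. Hence all pieces fix the same vertex, which proves (2).
\end{proof}

We produce separated subgroups by a ping-pong argument of a familiar kind; compare \cite{AH}. What makes it work is that the group $\Gamma$ of Section 3 commutes with $\sigma$. Note that $\Gamma$ contains $\iota=\overline W_{u_1}$.

\begin{prop}\label{pingpong}
Let $\phi\in H_g$ be pseudo-Anosov with $E(\phi)=\langle\phi\rangle\times Z$, and let $\eta_1,\dots,\eta_k\in H_g$ lie in distinct left cosets of $E(\phi)$. Put $\psi_j=\eta_j\phi^N$. Given $L$, the groups $\Gamma_j=\psi_j\Gamma\psi_j^{-1}$ are $L$-separated for all large $N$.
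\end{prop}

\begin{proof}
The torsion subgroup of $E(\phi)$ is $Z$, so $\sigma\notin E(\phi)$. Hence $\sigma$ commutes with no nontrivial power of $\phi$, and $\Gamma\cap E(\phi)=Z$. Fix $o\in\cC$ and write $x=\phi^{-N}o$. For each fixed $h\notin E(\phi)$ we have $h\phi^-\neq\phi^-$, so $(x\cdot hx)_o$ is bounded for $N\geq0$. We first prove the uniform bound
\begin{equation}\label{transverse}
\sup\{(x\cdot hx)_o: N\geq0,\ h\in\Gamma\setminus Z\}<\infty .
\end{equation}

Let $b$ bound $(x\cdot\sigma x)_o$, and put $c=d(o,\sigma o)$. Suppose that $h\in\Gamma$ and $(x\cdot hx)_o>b+c+2\delta$. Then $(\sigma x\cdot\sigma hx)_o>b+2\delta$. Applying \eqref{four} twice, along the sequence $x,hx,\sigma hx,\sigma x$, we get $(hx\cdot\sigma hx)_o\leq b+2\delta$. Since $h$ commutes with $\sigma$, we also have $(hx\cdot\sigma hx)_{ho}\leq b$. So both $o$ and $ho$ lie within $b+3\delta$ of $[hx,\sigma hx]$. For each of them, the distances to the two ends of this geodesic differ by at most $c$. Both are therefore near its midpoint, and $d(o,ho)\leq r$ for a constant $r$ independent of $h$ and $N$.

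By the Morse lemma, there is $r'$ such that $\phi^{-m}o$ lies within $r'$ of $[o,x]$ whenever $0\leq m\leq N$. Let $R$ be the constant of Theorem~\ref{cc} for $r+2\delta+2r'$, and fix $m$ with $d(o,\phi^{-m}o)\geq R+r+r'$. Suppose further that $(x\cdot hx)_o$ exceeds $d(o,\phi^{-i}o)+r'$ for all $0\leq i\leq m$. Then $N>m$, and Lemma~\ref{hyp}(1), applied to $[o,x]$ and $h[o,x]$, shows that $h$ moves $\phi^{-m}o$ by at most $r+2\delta+2r'$. So $h$ belongs to a finite set that does not depend on $N$. Each member of this set in $\Gamma\setminus Z$ has its own bound, and \eqref{transverse} follows.

The point $\psi_j^{-1}o$ is at a distance from $x$ that does not depend on $N$. So \eqref{transverse} bounds $(o\cdot ho)_{\psi_jo}$ uniformly for $h\in\Gamma_j\setminus Z$. Consequently
\[
d(o,ho)\geq(\psi_jo\cdot ho)_o=d(o,\psi_jo)-(o\cdot ho)_{\psi_jo}\geq\ell_N
\]
for all such $h$, where $\ell_N\to\infty$. For $i\neq j$ we have $\eta_i\phi^+\neq\eta_j\phi^+$, so $(\psi_io\cdot\psi_jo)_o$ is bounded. By \eqref{four}, there is $B$ such that, for all large $N$,
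\[
(ho\cdot h'o)_o\leq B\qquad\text{whenever }h\in\Gamma_i\setminus Z,\ h'\in\Gamma_j\setminus Z,\ i\neq j .
\]
Let $h_1\cdots h_l$ be a reduced word in the amalgamated product. Lemma~\ref{hyp}(2), applied to the points $h_1\cdots h_io$, shows that the word moves $o$ by at least $l(\ell_N-2B-2\delta)$. For large $N$ the amalgamated product therefore injects into $H_g$, and every cyclically reduced word with $l\geq2$ has $\tau>L$.
\end{proof}

\section{Construction of fibrations without sections via lantern substitution}

We first glue conjugates of the word $\overline W$ of Example~\ref{W} to obtain simply connected examples in genus two. The proof is the same in every even genus. We then show that the smallest of these examples are not fiber sums, and treat odd genus by six further lantern substitutions.

\begin{thm}\label{main1}
Let $g\geq2$ be even, and let $k\geq2$. There are infinitely many pairwise non-isomorphic hyperelliptic genus $g$ Lefschetz fibrations over $S^2$, with $k(2g+2)$ nonseparating and $2k$ separating singular fibers, that have simply connected total space and no section. For $g=2$, the total spaces are homeomorphic but not diffeomorphic to $(2k-3)\CP\#(6k-3)\CPb$.
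\end{thm}

Two lemmas provide the gluing maps. In both of them $g$ is even, and $\cN\subset\pi$ is the normal closure of the vanishing cycles of $\overline W$. These curves are liftable, so $\cN\neq\pi$. Twisted sums of Matsumoto's fibration and its relatives were used earlier to control the fundamental group in \cite{OS, Ko, FS}.

\begin{lem}\label{pi1}
There is $\eta\in H_g$ with $\cN\cdot\eta(\cN)=\pi$.
\end{lem}

\begin{proof}
Put $r=g+1$. The segments from $p$ to the $u_j$ lift to $2r$ arcs in the sphere $\Sigma/\iota$, which join the preimage of $p$ to the $2r$ branch points of $\Sigma\to\Sigma/\iota$. Numbered cyclically, they give a presentation
\[
\Lambda=\langle y_1,\dots,y_{2r}\mid y_1^2,\dots,y_{2r}^2,\ y_1\cdots y_{2r}\rangle
\]
of the orbifold fundamental group of $\Sigma/\iota$, in which $\pi$ is the subgroup of words of even length. The two lifts of one segment have indices $j$ and $j+r$. The vanishing cycle given by Lemma~\ref{lifts}(1) is the full preimage of the segment, so $y_jy_{j+r}\in\cN$ for $1\leq j\leq r$. Also $\cN$ is $\iota$-invariant, and hence normal in $\Lambda$.

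Consider the braid automorphism
\[
y_j\mapsto y_1y_{j+1}y_1^{-1}\ \ (j<r),\qquad y_r\mapsto y_1,\qquad y_j\mapsto y_j\ \ (j>r),
\]
and let $\eta\in H_g$ be a lift of the corresponding homeomorphism of $\Sigma/\iota$. Modulo $\cN\cdot\eta(\cN)$, we have $y_j=y_{j+r}$ for $j\leq r$, and $y_1y_{j+1}y_1^{-1}=y_{j+r}$ for $j<r$. By induction all $y_j$ equal $y_1$. So $\cN\cdot\eta(\cN)$ has index at most two in $\Lambda$, and it equals $\pi$.
\end{proof}

\begin{lem}\label{phi}
There is a pseudo-Anosov class $\phi\in H_g$ with $\phi(\cN)=\cN$ and $E(\phi)=\langle\phi\rangle\times Z$.
\end{lem}

\begin{proof}
Let $H$ be the stabilizer of $\cN$ in $H_g$. It contains the twist about every $\iota$-invariant curve that lies in $\cN$, and in particular all $\overline T_{px}$. In the mapping class group of $(S^2,S)$, the $T_{px}$ generate the point pushing subgroup of $p$. That subgroup contains pseudo-Anosov classes by Kra's theorem (see \cite{FM}), and their lifts to $\Sigma$ are pseudo-Anosov. So $H$ contains both a pseudo-Anosov class and a Dehn twist, and it is not virtually cyclic. Let $F\supset Z$ be the finite group of Theorem~\ref{special}. It remains to show that $|F|\leq2$.

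Let $b$ be a nonseparating vanishing cycle of $\overline W$, and let $c$ be an $\iota$-invariant curve meeting $b$ once. Let $Y$ be the one-holed torus that they fill. Its boundary is $\iota$-invariant and represents the commutator of $b$ and $c$, so it lies in $\cN$. Thus $t_b,t_{\partial Y}\in H$. Nontrivial powers of these twists centralize $F$, so $F$ fixes the isotopy classes of $b$ and $\partial Y$. Realize $F$ by isometries of a hyperbolic metric. Then $F$ preserves $Y$, acts faithfully on $H_1(Y)$, and preserves the line spanned by $b$. A finite subgroup of $SL_2(\mathbb{Z})$ that preserves a line lies in $\{\pm1\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
Take $\eta$ and $\phi$ from the two lemmas. The group $E(\phi)$ preserves $\cN$ and $\eta$ does not, so $\eta\notin E(\phi)$. Since $E(\phi)$ has infinite index in $H_g$, we can choose $\eta_1=1$, $\eta_2=\eta$, $\eta_3,\dots,\eta_k\in H_g$ in distinct left cosets. Let $\psi_j$ and $\Gamma_j$ be as in Proposition~\ref{pingpong}.

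Let $B_j$ be the word $\overline W$ with each letter conjugated by $\psi_j$, except that for odd $k$ we use $\overline W{}_p^2$ in place of $\overline W$ in the last word $B_k$. An even number of the $B_j$ have product $\iota$, and the exceptional one has product $\sigma^2=1$. So
\[
B_1B_2\cdots B_k=1
\]
defines a hyperelliptic Lefschetz fibration $f_N\colon X_N\to S^2$ with $n=k(2g+4)$ singular fibers of the stated types. Take $N$ so large that the $\Gamma_j$ are $L(g,n)$-separated. The monodromy group of $f_N$ lies in the group $G$ that they generate. It contains elements of $\Gamma_1\setminus Z$ and of $\Gamma_2\setminus Z$, so it fixes no vertex of the Bass--Serre tree.

\smallskip
\emph{There is no section.} Suppose that there is one, and apply Theorem~\ref{split}. The resulting family of curves is nonempty, since the monodromy group fixes no vertex. So at least two components of its complement in $S^2$ are disks.

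Let $D$ be such a disk. It contains critical values, and after conjugation in $G$ its monodromy group lies in some $\Gamma_j$. The local monodromy at each critical value is conjugate in $G$ to the corresponding letter of $B_1\cdots B_k$. By \eqref{malnormal}, all critical values in $D$ belong to $B_j$, and their local monodromies are $\Gamma_j$-conjugates of the corresponding letters. The product of these monodromies lies in $Z$. After conjugating by $\psi_j^{-1}$, we may apply Proposition~\ref{key}, and we find that $D$ contains all critical values of $B_j$.

Two different disks thus have different indices $j$. We may therefore choose $D$ so that $B_j$ is a conjugate of $\overline W$. The factorization over $D$ is then, up to global conjugation, the lift of a product $\beta$ as in Proposition~\ref{key}. By Lemma~\ref{lifts} its vanishing cycles $c_i$ are liftable, and the product of the $\hat t_{c_i}$ is $\hat\beta$, which is isotopic to $e_pe_q$. By \eqref{free} and Lemma~\ref{obstruction}, the pointed monodromy along $\partial D$ has infinite order. This contradicts Theorem~\ref{split}(1).

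\smallskip
\emph{There are infinitely many isomorphism classes.} Fix one class. There is a number $r$ such that the monodromy group of any fibration in it has a finite generating set that moves some point of $\cC$ by at most $r$. By Lemma~\ref{serre}, this fails for $f_N$ once the $\Gamma_j$ are $2r$-separated. So each class occurs for only finitely many $N$.

\smallskip
\emph{The total space.} The vanishing cycles of $B_1$ and $B_2$ normally generate
\[
\phi^N(\cN)\cdot\eta\phi^N(\cN)=\cN\cdot\eta(\cN)=\pi .
\]
Hence the complement of a regular fiber is simply connected, and so is $X_N$. Counting singular fibers and using the hyperelliptic signature formula \cite{Ma, En}, we compute
\begin{align*}
e(X_N)&=4-4g+k(2g+4),\\
\operatorname{sign}(X_N)&=-\frac{g+1}{2g+1}\,k(2g+2)+2k\Big(\frac{g^2}{2g+1}-1\Big)=-4k .
\end{align*}
A component of a separating singular fiber has square $-1$, so the intersection form is odd. By Freedman's theorem \cite{Fr}, $X_N$ is homeomorphic to $(2k-3)\CP\#(6k-3)\CPb$ when $g=2$, and to $\CP\#9\CPb$ when $k=2$ and $g$ is any even number.

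The manifold $X_N$ carries a symplectic form $\omega$ with symplectic fibers \cite{GS}. If $g=2$ and $k\geq3$, its Seiberg--Witten invariant is nonzero by \cite{Ta}, while that of the connected sum vanishes. Now let $k=2$, and let $K$ be the canonical class, so that $K^2=0$. If $X_N$ were diffeomorphic to $\CP\#9\CPb$, we would have $K\cdot[\omega]<0$, since all symplectic forms on that manifold are equivalent under deformation and diffeomorphism \cite{LL}. Then $-K$ and the fiber class $[\Sigma]$ would lie in the closure of the same component of the positive cone, which forces $K\cdot[\Sigma]\leq0$. But $K\cdot[\Sigma]=2g-2>0$ by adjunction.
\end{proof}

A Lefschetz fibration over $S^2$ is \emph{fiber sum indecomposable} if no simple closed curve of regular values, with critical values on both sides, has trivial monodromy; see \cite{BM}.

\begin{thm}\label{main2}
For every $g\geq2$ there is a hyperelliptic, fiber sum indecomposable, genus $g$ Lefschetz fibration over $S^2$ without a section. For even $g$ there are infinitely many, with total spaces homeomorphic but not diffeomorphic to $\CP\#9\CPb$.
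\end{thm}

\begin{proof}
Let $g$ be even, and take the fibrations $f_N$ with $k=2$. Only indecomposability remains to be proved. Let the equator separate the critical values of $B_1$ from those of $B_2$, and place the base point on it. Its monodromy is $\iota$. Let $c\subset P$ be a simple closed curve with critical values on both sides, in minimal position with the equator.

If $c$ lies in one hemisphere, Proposition~\ref{key} shows that its monodromy is outside $Z$, unless $c$ is parallel to the equator. Otherwise the equator cuts $c$ into arcs that alternate between the hemispheres. Each arc cuts off a nonempty proper subset of the critical values in its hemisphere. Close it up along the equator; the choice involved changes the monodromy only by a power of $\iota$. By Proposition~\ref{key}, the monodromy of the resulting loop lies in $\Gamma_1\setminus Z$ or in $\Gamma_2\setminus Z$, according to the hemisphere. So the monodromy of $c$ is a reduced word in $\Gamma_1*_Z\Gamma_2$. In every case it is nontrivial.

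Now let $g\geq3$ be odd. The word $W=W_pW_q$ lifts to $\sigma^2=1$ on $\Sigma$ and to $e_pe_q$ on $\hS$. However, Lemma~\ref{lifts} no longer applies to the letter $T_{pq}$, so we remove this letter by lantern substitutions. Put
\[
E_j=T_{pu_j}T_{qu_j},\qquad D_j=T_{pqu_j},\qquad R=E_4\cdots E_{g+1}.
\]
The lantern relation \eqref{lantern} says that $T_{pq}E_j=D_j$. Since $T_{pq}$ commutes with $D_j$, it commutes with $E_j$. Also $T_{qu_i}$ commutes with $T_{pu_j}$ for $i<j$. Hence
\[
W=T_{pq}\,T_{pu_1}\cdots T_{pu_{g+1}}\,T_{qu_1}\cdots T_{qu_{g+1}}\,T_{pq}=T_{pq}^2\,E_1E_2E_3R .
\]
Write $\beta\sim\beta'$ if the lifts of the two braids are isotopic both on $\Sigma$ and on $\hS$. The lifts of $W$ commute with the lifts of all pure braids, so cyclic permutations of $W$ or of $W^3$ do not change them. Therefore
\begin{align*}
W^3&\sim T_{pq}^6\,(E_3RE_1E_2)(E_2E_3RE_1)(E_1E_2E_3R)\\
&\sim T_{pq}^6\cdot RE_1\cdot E_2^2\cdot E_3R\cdot E_1^2\cdot E_2\cdot E_3^2\cdot(E_3^{-1}RE_3)\\
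&=RE_1\cdot D_2^2\cdot E_3R\cdot D_1^2\cdot E_2\cdot D_3^2\cdot(E_3^{-1}RE_3),
\end{align*}
where the last step consists of six lantern substitutions $T_{pq}E_j\to D_j$. By Lemma~\ref{lifts}, the last word lifts to a positive factorization $\prod t_{c_i}=1$ in $H_g$, with $6g-6$ nonseparating and six separating twists. All $c_i$ are liftable, and $\prod\hat t_{c_i}$ is isotopic to $e_pe_q$, which is a nontrivial deck transformation of $\hS\to\Sigma$.

Among the positive factorizations of $1$ in $H_g$ that have liftable curves and lift to a nontrivial deck transformation of $\hS\to\Sigma$, choose a shortest one. Hurwitz moves preserve these properties. If the fibration were a fiber sum, its factorization could be moved to a product of two shorter factorizations of $1$. Each would lift to a deck transformation, and one of the two would be nontrivial, contrary to our choice. So the fibration is indecomposable. A section would have trivial pointed monodromy along the boundary of a disk containing all critical values. Nontrivial deck transformations of $\hS\to\Sigma$ have no fixed points, so Lemma~\ref{obstruction} rules this out.
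\end{proof}

\begin{rmk}
In the examples of Theorem~\ref{main1}, a meridian of a regular fiber is null-homotopic in the complement of that fiber. So there is an immersed sphere that meets the fiber transversely in one point, and $f_N$ has a right inverse up to homotopy. The absence of a section is thus invisible in the homotopy class of $f_N$. Our proof applies to all sufficiently large $N$, and we have not computed how large $N$ must be.
\end{rmk}

\end{document}
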